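\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}

\title[Gap localization at arbitrary band edges]{Gap localization and guiding of TE-modes at arbitrary band edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study TE-polarized waves in a planar photonic crystal with a line defect. The dielectric functions are only assumed to be measurable and bounded between positive constants. We determine the exact number of eigenvalues which a weak defect of one sign creates in a spectral gap, with no hypothesis on the band edge. Weakness is measured in $L^1$, so thin defects of fixed contrast are included. We also show that the new modes are truly guided: the spectrum of a weak waveguide in a gap is absolutely continuous. Both results rest on a theorem about the background. A periodic divergence type operator in the plane with real, bounded, measurable coefficients has no flat bands, and it attains each gap edge at only finitely many quasimomenta.
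\end{abstract}

\maketitle

\section{Introduction}

A photonic crystal does not transmit light whose frequency lies in a band gap. A line defect may restore transmission, through modes which run along the defect and decay away from it. Does every defect, however weak, create such modes, and how many? Do they really propagate, or can their dispersion curve be flat?

Weak localization in gaps has been studied for Schr\"odinger operators in \cite{PLAJ,Ze} and for TM-polarization in \cite{BHPW}. In the TE case the defect changes the principal part of the operator. Brown, Hoang, Plum, Radosz and Wood \cite{B1} proved that a uniformly small increase of the dielectric function, strict on a ball, creates an eigenvalue. They assumed that the band edge is attained at a single transverse quasimomentum. Their sequel \cite{B2} allows several bands and finds the exact number of eigenvalues, assuming that no band function is constant and that the minima are non-degenerate. Whether the modes propagate is posed as an open problem in \cite{B1}. Positive answers are known for Helmholtz operators \cite{HR} and for sufficiently regular coefficients \cite{F2}.

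The obstacle to removing these hypotheses is that little is known about band functions when the principal coefficient jumps. Proofs of absolute continuity in the plane, which go back to Thomas \cite{Th}, require some regularity of this coefficient or of its determinant; see \cite{BS,SS,Da} and the survey \cite{Ku}. For bounded measurable coefficients, flat bands have been excluded near the bottom of the spectrum \cite{AKS} and, very recently, for generic coefficients \cite{FH}. In three dimensions they can occur \cite{F1}. Filonov and Kachkovskiy \cite{FK} showed that band edges in the plane are attained at finitely many points if the principal coefficient is $C^2$.

We prove both the absence of flat bands and the finiteness of band edges for all real, bounded, measurable, uniformly elliptic coefficients in the plane. To our knowledge both statements are new. From them we obtain a localization theorem with no hypothesis on the band edge, and an answer to the question of \cite{B1} for weak defects.

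Our method owes much to the work of Logunov, Malinnikova, Nadirashvili and Nazarov \cite{LMNN} on the Landis conjecture. The perforation of nodal domains, the auxiliary solution $\varphi$, the quasiconformal change of variables and the ray argument in Section \ref{sec:cyl} are adapted from that paper. There the change of variables is almost conformal, which is impossible for rough coefficients. We work instead on a cylinder, where a large distortion does no harm, and use a Floquet multiplier as the large parameter. We then compare an integer attached to each end of the cylinder. The link between band edges and multiple Floquet exponents comes from \cite{FK}. The counting of eigenvalues uses the Birman--Schwinger principle, as in \cite{B1,B2}.

\section{Problem statement}

The magnetic field of a time-harmonic TE-wave satisfies
\[
-\nabla\cdot\eps(\bx)^{-1}\nabla u=\lambda u,\qquad \bx=(x,y)\in\R^2 .
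\]

\subsection{Line defects}
The background $\eps_0$ and the perturbed medium $\eps_1$ are measurable functions with the following properties.
\begin{enumerate}
\item[(i)] $0<c_0\le\eps_j\le c_1$ for $j=0,1$.
\item[(ii)] $\eps_0$ is $\Z^2$-periodic, and $\eps_1$ has period $1$ in $x$.
\item[(iii)] $\eps_1=\eps_0$ for $|y|>R$.
\end{enumerate}
Let $L_j=-\nabla\cdot\eps_j^{-1}\nabla$ be the self-adjoint operator in $L^2(\R^2)$ defined by its form. It is the direct integral of operators $L_j(k_x)$ on the strip $\Omega=(0,1)\times\R$. Their form domain $\cH$ consists of the $H^1(\Omega)$-functions with $u(x+1,y)=e^{ik_x}u(x,y)$.

Fix $k_x\in\R$ and write $k=k_y$. The band functions $\lambda_s(k)$ of $L_0(k_x)$ and the Bloch waves $\psi_s(k)=\psi_s(\cdot,k)$ can be chosen real-analytic in $k\in\R$, the latter with values in $H^1_{\rm loc}$ and orthonormal in $L^2((0,1)^2)$ \cite[Theorem VII.3.9, Remark VII.4.22]{Kato}. Differentiating the form gives $|\lambda_s'|\le2(\lambda_s/c_0)^{1/2}$, so $\lambda_s\to\infty$ locally uniformly as $s\to\infty$.

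Let $0<\Lambda_0<\Lambda_1$, and suppose that $(\Lambda_0,\Lambda_1)$ contains no spectrum of $L_0(k_x)$. For an endpoint $\Lambda$ of this interval put
\begin{equation}\label{n}
n(\Lambda)=\frac12\sum_s\ \sum_{k\in[-\pi,\pi)}\operatorname{ord}_k(\lambda_s-\Lambda),
\end{equation}
where $\operatorname{ord}_k$ is the order of vanishing at $k$. Our main result is the following.

\begin{theorem}\label{main}
Assume that $\eps_1\ne\eps_0$ on a set of positive measure, and that either
\begin{itemize}
\item[$(+)$] $\eps_1\ge\eps_0$ and $\Lambda:=\Lambda_1\in\sigma(L_0(k_x))$, or
\item[$(-)$] $\eps_1\le\eps_0$ and $\Lambda:=\Lambda_0\in\sigma(L_0(k_x))$.
\end{itemize}
Then $n=n(\Lambda)$ is a finite positive integer. Counting eigenvalues with multiplicity, we have:
\begin{enumerate}
\item[(a)] $L_1(k_x)$ has at least $n$ eigenvalues in $(\Lambda_0,\Lambda_1)$ if
\begin{equation}\label{cond}
\max\left\{\norm{\eps_1/\eps_0}_\infty,\norm{\eps_0/\eps_1}_\infty\right\}<\Lambda_1/\Lambda_0 .
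\end{equation}
\item[(b)] There is $\kappa>0$, depending only on $\eps_0,c_0,c_1,R,k_x,\Lambda_0,\Lambda_1$, such that $L_1(k_x)$ has exactly $n$ eigenvalues in $(\Lambda_0,\Lambda_1)$ if $\norm{\eps_1-\eps_0}_{L^1(\Omega)}<\kappa$.
\end{enumerate}
\end{theorem}

The second theorem needs no sign condition.

\begin{theorem}\label{guided}
Let $(\Lambda_0,\Lambda_1)$ be a bounded spectral gap of $L_0$. There is $\kappa'>0$, depending only on $\eps_0,c_0,c_1,R$ and the gap, such that the spectrum of $L_1$ in $(\Lambda_0,\Lambda_1)$ is purely absolutely continuous if $\norm{\eps_1-\eps_0}_{L^1(\Omega)}<\kappa'$. In particular, the gap then contains no flat band and no bound state.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item At a non-degenerate edge, $n$ is the number of pairs $(s,k)$ at which the edge is attained, as in \cite{B2}. A zero of order $2m$ contributes $m$ eigenvalues.
\item Part (b) and Theorem \ref{guided} cover defects of any fixed contrast and small width.
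\item The smallness condition of \cite{B1} is
\[
\norm{\eps_1/\eps_0}_\infty\norm{1/\eps_1-1/\eps_0}_\infty<(\Lambda_1-\Lambda_0)/(\Lambda_0+1).
\]
Since $\eps_1/\eps_0-1=\eps_0\,(\eps_1/\eps_0)(1/\eps_0-1/\eps_1)$, it is more restrictive than \eqref{cond} when $\eps_0\le1$. This normalization can be reached by multiplying both media by a constant. Without it, the bound on the operator $K$ in \cite[Section 5]{B1} appears to need an extra factor $\norm{\eps_0}_\infty$, because the $H^1$-norm used there has the weight $1/\eps_0$. With that factor the same comparison holds.
\end{enumerate}
\end{remark}

\subsection{The background medium}
Let $L=-\nabla\cdot A\nabla+q$, where the symmetric matrix $A$ and the potential $q$ are real, bounded, measurable and $\Z^2$-periodic, and $A$ is uniformly positive definite. A \emph{Bloch solution} with quasimomentum $\bk=(k_x,k_y)\in\C^2$ is a non-zero weak solution of $Lu=\lambda u$ for which $e^{-i\bk\cdot\bx}u$ is periodic. For real $\bk$, let $E_1(\bk)\le E_2(\bk)\le\dots$ be the corresponding eigenvalues.

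\begin{theorem}\label{periodic}
Let $\lambda\in\R$.
\begin{enumerate}
\item[(a)] For each $k_x\in\C$, the set of $k_y\in\C$ for which a Bloch solution exists is discrete. The same holds with $k_x$ and $k_y$ interchanged. The spectrum of $L$ is purely absolutely continuous.
\item[(b)] There are only finitely many $\bk\in[-\pi,\pi]^2$ at which some $E_s$ has a local extremum with value $\lambda$.
\end{enumerate}
\end{theorem}

\section{Real solutions on a cylinder}\label{sec:cyl}

In this section we write $z=x+iy$ and study \emph{real} weak solutions on $\C$ of
\begin{equation}\label{eq}
-\nabla\cdot A\nabla w=Vw,\qquad K^{-1}\le A\le K,\quad |V|\le K,
\end{equation}
with $A$ real symmetric and $V$ real. Solutions are continuous, and Harnack's inequality holds \cite[Chapter 8]{GT}. We use three standard facts from \cite[Chapters 3, 5 and 16]{AIM}.
\begin{enumerate}
\item[(Q1)] Let $f$ be real with $\nabla\cdot\tilde A\nabla f=0$ in a disc, where $\tilde A$ is symmetric and $(4K)^{-1}\le\tilde A\le4K$. Define $f^*$ by requiring $\nabla f^*$ to be $\tilde A\nabla f$ rotated by $\pi/2$. Then $F=f+if^*$ satisfies $F_{\bar z}=\mu F_z$ with $|\mu|\le\mu_0(K)<1$.
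\item[(Q2)] For measurable $\mu$ with $|\mu|\le\mu_0$, the equation $\chi_{\bar z}=\mu\chi_z$ has a solution which is an orientation-preserving quasiconformal homeomorphism of $\C$. Every $H^1_{\rm loc}$-solution on an open set is a holomorphic function of $\chi$.
\item[(Q3)] The maps $\chi^{\pm1}$ preserve null sets. There is an increasing homeomorphism $\Theta$ of $[0,\infty)$, depending only on $K$, such that both satisfy
\[
\frac{|\chi^{\pm1}(z')-\chi^{\pm1}(z)|}{|\chi^{\pm1}(z'')-\chi^{\pm1}(z)|}\le\Theta\left(\frac{|z'-z|}{|z''-z|}\right).
\]
\end{enumerate}

\subsection{Nodal sets}
Write $Z=\{w=0\}$.

\begin{lemma}\label{gauge}
Let $U$ be open, and let $\varphi\in H^1_{\rm loc}(U)$ satisfy $\frac12\le\varphi\le\frac32$ and solve \eqref{eq} in $U\setminus Z$. Then $f=w/\varphi$ solves $\nabla\cdot\varphi^2A\nabla f=0$ in all of $U$.
\end{lemma}

\begin{proof}
Let $\theta\in C_c^\infty(U)$. The function $w\theta\in H^1$ is continuous, compactly supported and zero outside $U\setminus Z$, so it belongs to $H^1_0(U\setminus Z)$. Hence
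\[
\int\varphi^2A\nabla f\cdot\nabla\theta=\int A\nabla w\cdot\nabla(\varphi\theta)-\int A\nabla\varphi\cdot\nabla(w\theta)=\int Vw\varphi\theta-\int V\varphi w\theta=0. \qedhere
\]
\end{proof}

There is $r_0=r_0(K)<1/4$ such that, on every disc of radius $r_0$, the solution $p$ of \eqref{eq} with boundary value $1$ exists and satisfies $\frac12\le p\le\frac32$. By Lemma \ref{gauge}, (Q1) and (Q2), on this disc
\begin{equation}\label{local}
w/p+i(w/p)^*=\Phi\circ\chi\qquad\text{with $\Phi$ holomorphic}
\end{equation}
(compare \cite{Al}). Consequently, if $w\not\equiv0$, then $w$ vanishes on no open set and $Z$ is a null set. By the maximum principle for $w/p$, every circle of radius less than $r_0$ centred on $Z$ meets $Z$.

At $z_0\in Z$ we may normalize $(w/p)^*(z_0)=0$. If $\Phi$ then has a zero of order $m$, the set $Z$ near $z_0$ is homeomorphic to a star with $2m$ rays. We call $z_0$ a \emph{crossing} if $m\ge2$, that is, if $Z$ is not an arc near $z_0$.

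\begin{lemma}\label{crossing}
Every four-dimensional real space of solutions contains a non-zero solution with a crossing at $0$.
\end{lemma}

\begin{proof}
On $B(0,r_0)$ let $F_w$ be the left side of \eqref{local}, with $(w/p)^*(0)=0$. It is real-linear in $w$. Take points $0\ne z_l\to0$. The three real conditions $w(0)=0$, $F_w(z_l)=0$ have a solution $w_l$ in the unit sphere of our space. Along a subsequence $w_l\to w\not\equiv0$, and $F_{w_l}\to F_w$ locally uniformly.

On a small circle about $0$, the winding number of $F_w$ is the order $m$ at $0$. For large $l$, $F_{w_l}$ has the same winding number and at least two zeros inside the circle. Each zero has positive index by \eqref{local}. Thus $m\ge2$.
\end{proof}

The rest of this section proves the following result.

\begin{prop}\label{key}
There is $\tau_0=\tau_0(K)>0$ with the following property. Let $A$ and $V$ have period $1$ in $y$, and let $w$ be a real solution of \eqref{eq} with
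\begin{equation}\label{mult}
w(z+i)=e^{\tau}w(z),\quad\tau\ge\tau_0,\qquad |w(z)|\le Ce^{C|z|}.
\end{equation}
Suppose that there are real numbers $a_l^\pm$ and $x_l^\pm\to\pm\infty$ such that both sequences $a_l^\pm w(\cdot+x_l^\pm)$ converge locally uniformly to the same function $w_\infty\not\equiv0$. Then $w$ has no crossing.
\end{prop}

\subsection{Reduction to a harmonic function}

\begin{lemma}\label{reduction}
There are $C_0,r_*>0$, depending only on $K$, with the following property. Let $A,V$ have period $1$ in $y$, and let $w\not\equiv0$ be a real solution with $w(z+i)=e^\tau w(z)$. Then there exist an orientation-preserving homeomorphism $\chi$ of $\C$, an $i$-periodic (possibly empty) family of discs $B(\zeta_j,r_j)$ with $r_j\ge r_*$, and a real harmonic function $h$ outside the closures of these discs, such that:
\begin{enumerate}
\item[(i)] $\chi(z+i)=\chi(z)+i$ and $|\chi^{\pm1}(z)-\chi^{\pm1}(z')|\le\Theta(|z-z'|)$;
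\item[(ii)] $h(\zeta+i)=e^\tau h(\zeta)$ and $\frac12|h|\le|w\circ\chi^{-1}|\le\frac32|h|$;
\item[(iii)] the discs $B(\zeta_j,10r_j)$ are disjoint and contain no zero of $w\circ\chi^{-1}$, and with $m_j=|w(\chi^{-1}(\zeta_j))|$,
\[
C_0^{-1}m_j\le|h(\zeta)|\le C_0m_j\qquad\text{for } r_j<|\zeta-\zeta_j|<10r_j .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $M\ge4$ with $\Theta(2/M)\le1/10$. A number $\delta<r_0/M$ will be chosen below. All constants in this proof depend only on $K$.

\emph{Step 1: holes.} The set $Z$ descends to the cylinder $\mathcal C=\C/i\Z$. Choose a maximal set of points $z_j\in\mathcal C$ at distance at least $M\delta$ from each other and from $Z$. Put $D_j=\overline{B(z_j,\delta)}$ and $O=\mathcal C\setminus(Z\cup\bigcup D_j)$. We use the same letters for the lifts to $\C$.

Every $z$ lies within $M\delta$ of a point $c\in Z\cup\{z_j\}$. Each circle about $c$ of radius less than $\delta$ meets the complement of $O$. For $v\in C_c^\infty(O)$, integration along these circles gives
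$\norm{v}_{L^2(B(c,\delta))}\le2\pi\delta\norm{\nabla v}_{L^2(B(c,\delta))}$.
Together with Poincar\'e's inequality on $B=B(z,2M\delta)\supset B(c,\delta)$, this gives $\norm{v}_{L^2(B)}\le C\delta\norm{\nabla v}_{L^2(B)}$. Squaring and integrating over $z\in\mathcal C$, we obtain
\begin{equation}\label{poincare}
\norm{v}_{L^2(\mathcal C)}\le C\delta\norm{\nabla v}_{L^2(\mathcal C)},\qquad v\in H^1_0(O).
\end{equation}

\emph{Step 2: an auxiliary solution.} Let $O_l=O\cap\{|x|<l\}$. For small $\delta$, \eqref{poincare} and the Lax--Milgram lemma give $v_l\in H^1_0(O_l)$ with $-\nabla\cdot A\nabla v_l=V(1+v_l)$ in $O_l$. Extend $v_l$ by zero, and test the equation with $\omega^2v_l$, where $\omega=e^{-|x-x_0|}$. In the norm of $L^2(\mathcal C)$ we get
\[
K^{-1}\norm{\nabla(\omega v_l)}^2\le2K\norm{\omega v_l}^2+K\norm{\omega v_l}.
\]
By \eqref{poincare}, $\norm{\omega v_l}\le C\delta^2$ for small $\delta$, uniformly in $x_0$ and $l$. The local boundedness estimate up to the boundary \cite[Theorem 8.25]{GT} holds in arbitrary domains. On discs of radius $\delta$ it yields
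\[
|v_l|\le C\Big(\delta^{-1}\sup_z\norm{v_l}_{L^2(B(z,\delta))}+\delta^2\Big)\le C\delta .
\]
Fix $\delta$ so small that $|v_l|\le\frac12$. By Caccioppoli's inequality, a subsequence of $1+v_l$ converges weakly in $H^1_{\rm loc}(\mathcal C)$. Its limit $\varphi$ solves \eqref{eq} in $O$, and $\frac12\le\varphi\le\frac32$.

\emph{Step 3: change of variables.} By Lemma \ref{gauge}, $f=w/\varphi$ solves $\nabla\cdot\varphi^2A\nabla f=0$ outside the $D_j$. Let $\mu$ be the coefficient from (Q1), set equal to zero on the $D_j$ and where $\nabla f=0$. It does not depend on the local choice of $f^*$, and it is $i$-periodic because $f(z+i)=e^\tau f(z)$.

Take $\chi$ from (Q2), normalized by $\chi(0)=0$ and $\chi(i)=i$. Since $\chi(\cdot+i)$ solves the same equation, it is an affine function of $\chi$. This affine map has no fixed point, so $\chi(z+i)=\chi(z)+i$. Now (Q3) with $z''=z+i$ gives (i). By (Q2), $h=f\circ\chi^{-1}$ is harmonic outside $\bigcup\chi(D_j)$, and it satisfies (ii).

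Put $\zeta_j=\chi(z_j)$ and $r_j=\max_{D_j}|\chi-\zeta_j|$. By (Q3), $r_j\ge r_*:=1/\Theta(1/\delta)$, and by the choice of $M$,
\[
B(\zeta_j,10r_j)\subset\chi(B(z_j,M\delta/2)).
\]
The discs $B(z_j,M\delta/2)$ are disjoint, and $w$ has no zero in $B(z_j,M\delta)$. Harnack's inequality for $w$ gives (iii).
\end{proof}

We call the discs $B_j=B(\zeta_j,2r_j)$ \emph{holes}, and write $\zeta=\xi+i\eta$.

\subsection{A maximum principle}

\begin{lemma}\label{maxp}
There is $\tau_0=\tau_0(K)>0$ such that the following holds for $\tau\ge\tau_0$. Let $\omega_1,\dots,\omega_N$, $N\ge1$, be points whose real parts are at least $1$ apart. Suppose that each is either the centre of a hole or a common zero of $h$ and $\nabla h$. Then $h$ satisfies no bound
\begin{equation}\label{growth}
|h(\zeta)|\le Ce^{\tau\eta+s\xi+\beta|\xi|}\qquad\text{with } s\in\R,\ \beta<\pi N .
\end{equation}
\end{lemma}

\begin{proof}
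Assume \eqref{growth}, and put
\[
P(\zeta)=\prod_{l=1}^N\sinh\pi(\zeta-\omega_l),\qquad\Psi(\zeta)=e^{\tau\eta+s\xi}|P(\zeta)| .
\]
Then $\Psi(\zeta+i)=e^\tau\Psi(\zeta)$. By Lemma \ref{reduction}(iii), the zeros of $P$ are at distance at least $r_*$ from every $\partial B_j$. Define
\[
S=\sup_j\ \max_{\partial B_j}\ m_j/\Psi,
\]
with $S=0$ if there are no holes. The quotients are invariant under translation by $i$, and by \eqref{growth} they tend to zero as $|\xi|\to\infty$. So the supremum is attained if there is a hole.

Let $G=\C\setminus\bigcup B_j$. The function $(h_\xi-ih_\eta)e^{i\tau\zeta-s\zeta}/P$ is holomorphic near $G$, since the zeros of $P$ are simple and those in $G$ are zeros of $\nabla h$. Its modulus $|\nabla h|/\Psi$ is $i$-periodic. The gradient estimate for harmonic functions on discs of radius $r_*/2$ shows that this modulus tends to zero as $|\xi|\to\infty$. It also shows that $|\nabla h|\le C_1m_j$ on $\partial B_j$, with $C_1=4C_0/r_*$. The maximum principle on the cylinder gives
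\begin{equation}\label{grad}
|\nabla h|\le C_1S\,\Psi\quad\text{on } G.
\end{equation}
If there are no holes, $h$ is constant, and hence zero because $e^\tau\ne1$. This is impossible.

So let $m_j=S\Psi(\zeta^*)$ with $\zeta^*\in\partial B_j$, and put $\zeta(t)=\zeta^*-it$. Since $|\sinh\pi\zeta|^2=\sinh^2\pi\xi+\sin^2\pi\eta$,
\[
\frac{|P(\zeta(t))|^2}{|P(\zeta^*)|^2}\le\prod_{l=1}^N\left(1+|\sinh\pi(\zeta^*-\omega_l)|^{-2}\right)\le C_2^2 .
\]
Here $C_2$ depends only on $r_*$, and not on $N$. Indeed, $|\sinh\pi(\zeta^*-\omega_l)|\ge c(r_*)e^{\pi|\re(\zeta^*-\omega_l)|}$, and the real parts of the $\omega_l$ are $1$-separated. Therefore
\begin{equation}\label{ray}
S\,\Psi(\zeta(t))\le C_2e^{-\tau t}m_j,\qquad t\ge0.
\end{equation}

The point $\zeta(5r_j)$ is at distance between $3r_j$ and $7r_j$ from $\zeta_j$, so $|h(\zeta(5r_j))|\ge m_j/C_0$. Follow the ray from this point until it first meets the boundary of a hole $B_{j'}$, at $t=t_1$. There
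\[
|h(\zeta(t_1))|\le C_0m_{j'}\le C_0S\,\Psi(\zeta(t_1))\le C_0C_2e^{-5\tau r_*}m_j .
\]
If the ray meets no hole, put $t_1=\infty$; then $h(\zeta(t))\to0$ by Lemma \ref{reduction}(ii). In either case we integrate \eqref{grad} over $5r_j<t<t_1$ and use \eqref{ray} to find
\[
C_0^{-1}\le C_2\,(C_0+C_1/\tau)\,e^{-5\tau r_*}.
\]
This is false once $\tau$ exceeds a number depending only on $K$.
\end{proof}

\subsection{The two ends}

\begin{proof}[Proof of Proposition \ref{key}]
Take $\tau_0$ from Lemma \ref{maxp}. Lemma \ref{reduction}(i) implies $|\chi^{-1}(\zeta)|\le C(1+|\zeta|)$. Hence \eqref{mult} gives \eqref{growth} with $s=0$ and some finite $\beta$. If there were infinitely many holes modulo $i$, we could apply Lemma \ref{maxp} to more than $\beta/\pi$ of their centres. So there are only finitely many, and $h$ is harmonic for large $|\xi|$.

There, $(h_\xi-ih_\eta)e^{i\tau\zeta}$ is holomorphic, $i$-periodic and of at most exponential growth. It does not vanish identically at either end, for otherwise $w$ would vanish on an open set. As a function of $e^{2\pi\zeta}$, it is thus meromorphic and of finite order at $0$ and at $\infty$. We integrate its leading Laurent terms along vertical lines from $\eta=-\infty$, where $h$ tends to zero. This gives integers $j_\pm$ and numbers $b_\pm\ne0$ such that, uniformly in $\eta$,
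\begin{equation}\label{ends}
h(\zeta)=\re\big(b_\pm e^{\gamma_\pm\zeta}\big)+o\big(|e^{\gamma_\pm\zeta}|\big)\quad\text{as }\xi\to\pm\infty,\qquad\gamma_\pm=2\pi j_\pm-i\tau .
\end{equation}

We claim that $j_+=j_-$. Fix one of the two signs and drop it from the notation. By Lemma \ref{reduction}(i) and the Arzel\`a--Ascoli theorem, a subsequence of $\chi(\cdot+x_l)-\chi(x_l)$ converges locally uniformly, together with the inverses, to a homeomorphism $\chi_\infty$. Both $\chi$ and $\chi_\infty$ preserve orientation and commute with translation by $i$. Hence they fix each end of the cylinder.

By \eqref{ends}, along a further subsequence,
\[
|e^{-\gamma\chi(x_l)}|\,h(\chi(x_l)+\zeta)\to\re(b'e^{\gamma\zeta})
\]
locally uniformly, with $b'\ne0$. Since $a_lw(\cdot+x_l)$ has a non-zero limit, the numbers $|a_le^{\gamma\chi(x_l)}|$ are bounded above and away from zero. Lemma \ref{reduction}(ii) now gives
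\[
C^{-1}|\re(b'e^{\gamma\chi_\infty})|\le|w_\infty|\le C|\re(b'e^{\gamma\chi_\infty})| .
\]
So the components of $\{w_\infty\ne0\}$ are the preimages under $\chi_\infty$ of the strips
\[
\Pi_m=\{\zeta:\ |2\pi j\eta-\tau\xi+\arg b'-m\pi|<\pi/2\},\qquad m\in\Z.
\]
Translation by $i$ maps $\Pi_m$ to $\Pi_{m+2j}$. Modulo this translation there are therefore $2|j|$ components if $j\ne0$, and infinitely many if $j=0$. If $j\ne0$, then on $\Pi_m$
\[
\re(\gamma\zeta)=2\pi j\xi+\tau\eta=\Big(2\pi j+\frac{\tau^2}{2\pi j}\Big)\xi+O(1).
\]
Hence $w_\infty$ is bounded on the part $x>0$ of a component if and only if $j<0$. Thus $j$ is determined by $w_\infty$ alone, which proves the claim.

It follows that $|h|\le Ce^{\tau\eta+2\pi j_+\xi}$ wherever $h$ is defined. Suppose $w$ has a crossing $z_0$. Then $h$ is harmonic near $\omega_1=\chi(z_0)$ and its zero set is not an arc there, so $h(\omega_1)=0$ and $\nabla h(\omega_1)=0$. This contradicts Lemma \ref{maxp} with $N=1$, $s=2\pi j_+$ and $\beta=0$.
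\end{proof}

\section{The band functions}

We now prove Theorem \ref{periodic}. Fix $\lambda\in\R$. For $\bk\in\C^2$, let $\cF(\bk)$ be the space of solutions of $Lu=\lambda u$ of the form
\[
u=e^{i\bk\cdot\bx}(p_1+ixp_0),\qquad p_0,p_1\in H^1(\R^2/\Z^2).
\]
The functions $p_0,p_1$ are continuous, because $u$ and its translates are.

\begin{lemma}\label{dim}
There is $\tau_1$ such that, for all $\tau\ge\tau_1$ and $k_x\in\C$, the space $U=\sum_{m=0}^3\cF(k_x,m\pi/2-i\tau)$ satisfies $\dim(U+\overline U)\le3$.
\end{lemma}

\begin{proof}
The space $U+\overline U$ is the complexification of $\{\re u:u\in U\}$. If its dimension is at least four, Lemma \ref{crossing} with $V=\lambda-q$ gives $w=\re u\not\equiv0$ with a crossing. We have $w(z+4i)=e^{4\tau}w(z)$, and $w$ grows at most exponentially.

Write $u=u_1+xu_0$, where $u_j(z+1)=\rho u_j(z)$ and $\rho=e^{ik_x}$. Choose integers $n_l\to\infty$ with $(\rho/|\rho|)^{n_l}\to1$. If $\re u_0\not\equiv0$, then for both signs
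\[
(\pm n_l)^{-1}|\rho|^{\mp n_l}w(\cdot\pm n_l)\to\re u_0
\]
locally uniformly. Otherwise $w=\re u_1$, and $|\rho|^{\mp n_l}w(\cdot\pm n_l)\to w$. In both cases $w(4z)$ contradicts Proposition \ref{key}, provided that $4\tau\ge\tau_0(K)$, where $K$ is a bound as in \eqref{eq} for $A(4z)$ and $16V(4z)$.
\end{proof}

The elements of $\cF(k_x,m\pi/2-i\tau)$ have the multiplier $i^me^\tau$ in the $y$-direction. Hence the sum defining $U$ is direct, and $\cF(k_x,\pi/2-i\tau)$ meets its complex conjugate only in $0$. For $\tau\ge\tau_1$ and all $k_x\in\C$ we conclude that
\begin{gather}
\cF(k_x,m\pi/2-i\tau)=\{0\}\quad\text{for some } m\in\{0,1,2,3\},\label{one}\\
\dim\cF(k_x,\pi/2-i\tau)\le1.\label{two}
\end{gather}

\begin{proof}[Proof of Theorem \ref{periodic}]
The operators $T(\bk)=e^{-i\bk\cdot\bx}(L-\lambda)e^{i\bk\cdot\bx}$ from $H^1(\R^2/\Z^2)$ to its dual are Fredholm of index zero and polynomial in $\bk$.

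(a) By \eqref{one}, $T(k_x,k_y)$ is invertible for some $k_y$. By the analytic Fredholm theorem it is invertible for all $k_y$ outside a discrete set. We may interchange $x$ and $y$. For real $k_x$ it follows that none of the analytic band functions of $k_y$ is constant. This implies absolute continuity on each strip, and hence for $L$ \cite[Theorems XIII.85 and XIII.86]{RS}.

(b) The function $e^{i\bk\cdot\bx}(p_1+ixp_0)$ is a solution exactly when
\begin{equation}\label{chain}
T(\bk)p_0=0,\qquad T(\bk)p_1+\partial_{k_x}T(\bk)\,p_0=0 .
\end{equation}
So $\cF(\bk)$ is isomorphic to the kernel of a holomorphic family of Fredholm operators. Locally, a Schur complement reduces this family to a holomorphic matrix. Therefore
\[
\Sigma=\{\bk\in\C^2:\dim\cF(\bk)\ge2\}
\]
is locally given by the vanishing of minors, and it is a closed analytic set. By \eqref{two} it does not meet $\C\times\ell$, where $\ell=\{\pi/2-i\tau:\tau\ge\tau_1\}$. It is thus the union of a discrete set and a curve $\Gamma$.

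We show that $\Gamma$ is empty, by a classical argument on omitted values (Julia, Tsuji). By (a), the set $X=\{k_y:(0,k_y)\in\Gamma\}$ is discrete. On $\C\setminus X$ put
\[
d(k_y)=\inf\{|k_x|:(k_x,k_y)\in\Gamma\}\in(0,\infty].
\]
The complement of a curve in $\C^2$ is pseudoconvex. By Hartogs' theorem, $-\log d$ is therefore subharmonic or identically $-\infty$ \cite[Section 2.6]{Ho}. It equals $-\infty$ on the half-line $\ell$, which is not polar, so it is identically $-\infty$. Thus $\Gamma\subset\C\times X$, and $\Gamma$ is a union of lines $k_y=\mathrm{const}$. By (a) there are no such lines. Hence $\Sigma$ is discrete.

Finally, let $E_s$ have a local extremum with value $\lambda$ at $\bk$. If $\dim\ker T(\bk)\ge2$, then $\bk\in\Sigma$. Otherwise $E_s$ is simple and analytic near $\bk$, with an analytic eigenvector $p$, and $\partial_{k_x}E_s(\bk)=0$. Differentiating $Tp=(E_s-\lambda)p$ shows that $(p_0,p_1)=(p,\partial_{k_x}p)$ solves \eqref{chain}. So does $(0,p)$, and again $\bk\in\Sigma$.
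\end{proof}

\section{Birman--Schwinger-type reformulation}

We return to the setting of Theorem \ref{main}. Put $\nu=1$ in case $(+)$ and $\nu=-1$ in case $(-)$, and let $\Lambda'$ be the endpoint other than $\Lambda$. Each band lies on one side of the gap. We call it \emph{active} if it lies on the side of $\Lambda$.

By Theorem \ref{periodic}(a), the functions $\lambda_s-\Lambda$ have finitely many zeros per period, each of finite order. The orders are even, since these functions do not change sign. There is at least one zero, since $\Lambda$ is in the spectrum. Choose a closed interval $I$ of length $2\pi$ with no zero at its endpoints. List the zeros in $I$ as pairs $(s_j,k_j)$, with orders $2m_j$. Then $n=\sum_jm_j$ is a finite positive integer.

Set $W=|1/\eps_0-1/\eps_1|$ and $Q=W^{1/2}\nabla:\cH\to L^2(\Omega)^2$. As maps from $\cH$ to its dual $\cH'$, we have $L_1(k_x)=L_0(k_x)-\nu Q^*Q$. For $\lambda\in(\Lambda_0,\Lambda_1)$ define the bounded self-adjoint operator
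\[
B(\lambda)=\nu\,Q(L_0(k_x)-\lambda)^{-1}Q^* .
\]
It is norm-continuous in $\lambda$. The map $u\mapsto Qu$ is a bijection from $\ker(L_1(k_x)-\lambda)$ onto $\ker(B(\lambda)-1)$, with inverse $g\mapsto\nu(L_0(k_x)-\lambda)^{-1}Q^*g$.

The Bloch expansion of the resolvent, extended by density from $L^2$ to $\cH'$ (see \cite[Section 3]{B2}), gives
\begin{equation}\label{bloch}
\langle B(\lambda)g,g\rangle=\frac{\nu}{2\pi}\sum_s\int_I\frac{|g_s(k)|^2}{\lambda_s(k)-\lambda}\,dk,\qquad g_s(k)=\int_\Omega g\cdot\overline{Q\psi_s(k)} .
\end{equation}
The active terms are non-negative and the others are non-positive. All of them increase as $\lambda$ moves towards $\Lambda$.

Let $\vartheta=\norm{\eps_0W}_\infty$. Then $\norm{Qu}^2\le\vartheta\int_\Omega\eps_0^{-1}|\nabla u|^2$, and so $Q(L_0(k_x)+\alpha)^{-1}Q^*\le\vartheta$ for $\alpha>0$. Letting $\alpha\to0$ in the corresponding expansion, we get
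\begin{equation}\label{form}
\frac1{2\pi}\sum_s\int_I\frac{|g_s(k)|^2}{\lambda_s(k)}\,dk\le\vartheta\norm g^2 .
\end{equation}
On each side of the gap, $t/|t-\lambda|$ is largest for $t\ge0$ at the endpoint of the gap. Hence in \eqref{bloch}
\begin{equation}\label{sides}
\sum_{\text{active}}\le\frac{\vartheta\Lambda}{|\Lambda-\lambda|}\norm g^2,\qquad
\sum_{\text{not active}}\ge-\frac{\vartheta\Lambda'}{|\Lambda'-\lambda|}\norm g^2 .
\end{equation}

Put $\vartheta_*=1-c_0/(2c_1)<1$. There is $s_*$, independent of $\eps_1$, such that the terms with $s>s_*$ in \eqref{bloch} contribute at most $\vartheta_*\norm g^2$ throughout the gap. In case $(-)$ this holds because high bands are not active. In case $(+)$ it follows from \eqref{form}, since $\vartheta\le1-c_0/c_1$ and $\lambda_s/(\lambda_s-\Lambda_1)\to1$. We take $s_*\ge\max_js_j$. The terms with $s\le s_*$ are integrals of continuous families of rank-one operators, and so define a compact operator. Thus the spectrum of $B(\lambda)$ above $\vartheta_*$ is discrete.

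\begin{lemma}\label{count}
Let $\beta_m(\lambda)=\sup_{\dim Y=m}\ \inf_{g\in Y,\,\norm g=1}\langle B(\lambda)g,g\rangle$. The number of eigenvalues of $L_1(k_x)$ in $(\Lambda_0,\Lambda_1)$, with multiplicity, is the number of indices $m$ for which $\beta_m$ takes the value $1$.
\end{lemma}

\begin{proof}
By the min-max principle, the multiplicity of $\lambda$ is the number of $m$ with $\beta_m(\lambda)=1$. Each $\beta_m$ is continuous and monotone. If it took the value $1$ twice, $L_1(k_x)$ would have an interval of eigenvalues, which is impossible in a separable space.
\end{proof}

\section{Existence of spectrum for weak perturbations}

Define
\[
\phi_{j,r}=\partial_k^r\psi_{s_j}(k_j),\qquad Y_0=\operatorname{span}\{Q\phi_{j,r}:0\le r<m_j\}\subset L^2(\Omega)^2 .
\]

\subsection{Lower bound}

\begin{lemma}\label{lower}
We have $\dim Y_0=n$, and $\beta_n(\lambda)\to+\infty$ as $\lambda\to\Lambda$.
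\end{lemma}

\begin{proof}
Differentiate $(L_0-\Lambda)\psi_s(k)=(\lambda_s(k)-\Lambda)\psi_s(k)$ with respect to $k$. This shows that each $\phi_{j,r}$ with $r<m_j$ solves $L_0u=\Lambda u$ weakly on $\R^2$. Suppose that $Qu=0$ for $u=\sum a_{j,r}\phi_{j,r}$. Then $\nabla u=0$ on a set of positive measure. Lemma \ref{critical} below, applied to $\re u$ and $\im u$, gives $u\equiv0$.

For $l\in\Z$, the function $e^{-ik_jl}\phi_{j,r}(x,y+l)$ is a polynomial in $l$ with leading term $(il)^r\psi_{s_j}(k_j)$. The sequences $l^re^{ikl}$ are linearly independent for distinct pairs $(r,k\bmod2\pi)$, and Bloch waves with the same $k$ are orthonormal. By considering the largest $r$ which occurs, we see that all $a_{j,r}$ vanish. Hence $\dim Y_0=n$.

A unit vector $g\in Y_0$ is not orthogonal to all the $Q\phi_{j,r}$. So for some $j$, the function $g_{s_j}$ vanishes at $k_j$ to an order less than $m_j$, and
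\[
\int_I\frac{|g_{s_j}(k)|^2}{|\lambda_{s_j}(k)-\Lambda|}\,dk=\infty .
\]
By monotone convergence and the second inequality in \eqref{sides}, $\langle B(\lambda)g,g\rangle$ increases to $+\infty$ as $\lambda\to\Lambda$. By Dini's theorem the divergence is uniform on the unit sphere of $Y_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Let $t$ be the left side of \eqref{cond}. Then $\vartheta=1-1/t$ in case $(+)$ and $\vartheta=t-1$ in case $(-)$. In both cases \eqref{cond} says that $\vartheta\Lambda<\Lambda_1-\Lambda_0$. By \eqref{sides}, $\beta_1(\lambda)<1$ for $\lambda$ near $\Lambda'$. By Lemma \ref{lower} and continuity, each of $\beta_1,\dots,\beta_n$ takes the value $1$. Now apply Lemma \ref{count}.
\end{proof}

\subsection{Upper bound}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Let
\[
\varrho=\max\{\norm{Q\partial_k^r\psi_s(k)}_{L^2(\Omega)}:\ s\le s_*,\ r\le n,\ k\in I\}.
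\]
The gradients which occur here form a compact subset of $L^2(\Omega\cap\{|y|<R\})^2$, so their squares are uniformly integrable. Also $W\le1/c_0$ and $W\le c_0^{-2}|\eps_1-\eps_0|$. Hence $\varrho\to0$ as $\norm{\eps_1-\eps_0}_{L^1(\Omega)}\to0$. The constants $C$ below do not depend on $\eps_1$.

At the midpoint of the gap, \eqref{bloch} gives $\beta_1\le\vartheta_*+C\varrho^2$.

If $g\perp Y_0$, then $g_{s_j}$ vanishes at $k_j$ to order at least $m_j$. Taylor's formula near the $k_j$, and $|g_s|\le\varrho\norm g$ elsewhere, give
\[
|g_s(k)|^2\le C\varrho^2|\lambda_s(k)-\Lambda|\norm g^2\le C\varrho^2|\lambda_s(k)-\lambda|\norm g^2
\]
for all active $s\le s_*$, all $k\in I$ and all $\lambda$ in the gap. So $\beta_{n+1}\le\vartheta_*+C\varrho^2$ throughout the gap.

For small $\kappa$ both bounds are less than $1$. By Lemma \ref{lower}, exactly $\beta_1,\dots,\beta_n$ take the value $1$, and Lemma \ref{count} completes the proof.
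\end{proof}

\subsection{Propagation along the defect}

\begin{proof}[Proof of Theorem \ref{guided}]
Let $\lambda\in[\Lambda_0,\Lambda_1]\setminus\sigma(L_0(k_x))$ and $u\in\cH$. Then
\[
(L_0(k_x)-\lambda)u=(L_1(k_x)-\lambda)u-\nabla\cdot(\eps_0^{-1}-\eps_1^{-1})\nabla u .
\]
We invert $L_0(k_x)-\lambda$ and estimate $\nabla u$ on $\{|y|<R\}$ by Caccioppoli's inequality. This gives
\begin{equation}\label{apriori}
\norm u_{\cH}\le C\Big(\norm{(L_1(k_x)-\lambda)u}_{\cH'}+\norm u_{L^2(\Omega\cap\{|y|<R+1\})}\Big).
\end{equation}
Here $C$ is uniform in $\eps_1$, and in $\lambda$ at a positive distance from $\sigma(L_0(k_x))$. By Rellich's theorem and symmetry, $L_1(k_x)-\lambda$ is Fredholm of index zero. In particular, the spectrum of $L_1(k_x)$ in the gap is discrete.

Any point at which some $E_s$ equals $\Lambda_0$ or $\Lambda_1$ is an extremum of $E_s$. By Theorem \ref{periodic}(b) there are finitely many such points. So we can choose a real $k_x^*$ with $\sigma(L_0(k_x^*))\cap[\Lambda_0,\Lambda_1]=\emptyset$.

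We claim that $L_1(k_x^*)$ has no eigenvalue in the gap if $\kappa'$ is small. Otherwise there are media $\eps_1^{(l)}$ with $\norm{\eps_1^{(l)}-\eps_0}_{L^1(\Omega)}\to0$, eigenvalues $\lambda^{(l)}\to\lambda\in[\Lambda_0,\Lambda_1]$, and eigenfunctions $u_l$ of norm $1$ in $\cH$ which converge weakly to some $u$. By \eqref{apriori} and Rellich's theorem, $u\ne0$. For every $v\in\cH$ we have $\nabla v/\eps_1^{(l)}\to\nabla v/\eps_0$ in $L^2$. Hence $(L_0(k_x^*)-\lambda)u=0$, a contradiction.

Now fix $\lambda$ in the gap. After conjugation by $e^{ik_xx}$, the family $L_1(k_x)-\lambda$ is polynomial in $k_x$. It is Fredholm in a connected neighbourhood of $\R$ and invertible at $k_x^*$. So $\lambda$ is an eigenvalue only for a discrete set of real $k_x$.

Locally, the eigenvalues of $L_1(k_x)$ in the gap form finitely many analytic curves \cite[Chapter VII]{Kato}, and we have just shown that none is constant. If $\mathcal N\subset(\Lambda_0,\Lambda_1)$ is a Borel null set, it follows that $\sigma(L_1(k_x))\cap\mathcal N=\emptyset$ for almost every $k_x$. The spectral projection of $L_1$ for $\mathcal N$ therefore vanishes.
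\end{proof}

\section{Concluding remarks and open problems}

Theorems \ref{main} and \ref{guided} together show that every sufficiently weak, non-trivial defect of one sign inserts an interval of absolutely continuous spectrum into a given gap of $L_0$, and creates no bound state there. No property of the band structure has to be checked.

The question of \cite{B1} is answered here only for weak defects and for frequencies in a gap. For strong defects with discontinuous coefficients, and for eigenvalues embedded in the bands of $L_0$, it remains open. The argument of Section \ref{sec:cyl} uses real solutions of a scalar equation in the plane, so it does not extend as it stands to magnetic operators or to the full Maxwell system.

\section{Appendix: critical sets have measure zero}

The following lemma allows us to dispense with the ball on which the defect is strictly positive in \cite{B1,B2}.

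\begin{lemma}\label{critical}
Let $w\not\equiv0$ be a real solution of \eqref{eq} with constant $V=\Lambda\ne0$. Then $E=\{\nabla w=0\}$ is a null set.
\end{lemma}

\begin{proof}
Suppose not. Since $Z$ is a null set, $E$ has a density point $z_0$ with $w(z_0)\ne0$. Let $B_r=B(z_0,r)$ and $J(r)=\norm{\nabla w}_{L^2(B_r)}$, and let $w_r$ be the mean of $w$ over $B_r$. Take a cut-off function $0\le\theta\le1$, supported in $B_r$ and equal to $1$ on $B_{r/2}$, with $|\nabla\theta|\le4/r$.

Testing the equation with $\theta$ gives $J(r)\ge cr^2$ for small $r$. By the Sobolev--Poincar\'e inequality in the plane, as $r\to0$,
\[
\norm{w-w_r}_{L^2(B_r)}\le C\norm{\nabla w}_{L^1(B_r)}\le C|B_r\setminus E|^{1/2}J(r)=o(r)J(r).
\]
Testing with $\theta^2(w-w_r)$ and using $r^2\le J(r)/c$, we find
\[
J(r/2)^2\le Cr^{-2}\norm{w-w_r}^2_{L^2(B_r)}+Cr\norm{w-w_r}_{L^2(B_r)}=o(1)J(r)^2 .
\]
So $J(r/2)\le J(r)/8$ for all small $r$. Iterating this contradicts $J(r)\ge cr^2$.
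\end{proof}

\end{document}
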